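\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\kk}{\Bbbk}
\newcommand{\G}{\Gamma}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\B}{\mathfrak{B}}
\newcommand{\CC}{\mathfrak{C}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sm}{\setminus}
\newcommand{\ext}{{\textstyle\bigwedge^2}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
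\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The isomorphism problem for Bestvina-Brady groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F36 (primary), 20F14, 20F40, 05C65 (secondary)}

\begin{abstract}
We classify the finitely generated Bestvina-Brady groups. Two connected
graphs define isomorphic groups if and only if they differ by a sequence
of elementary moves, called edge twists. The Chen Lie algebra over any
field is a complete invariant, and so is the pro-$p$ completion at any
prime. As an application, we show that the Bestvina-Brady group of a
connected graph is an Artin group if and only if the graph is dually chordal.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

\subsection{Bestvina-Brady groups}

Let $\G$ be a finite simple graph with vertex set $V$. The right-angled
Artin group $G_\G$ is generated by $V$, subject to the requirement that
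adjacent vertices commute. The elements of total exponent zero form the
Bestvina-Brady group $N_\G$. By \cite{BB}, finite generation of $N_\G$
amounts to connectivity of $\G$, and finite presentability amounts to
simple connectivity of the flag complex $\Delta_\G$.

The group $G_\G$ determines the graph \cite{KMNR,Dr}. The group $N_\G$
does not, since all trees with $n$ edges give the free group of rank $n$.
Papadima and Suciu \cite{PS} computed the associated graded Lie algebra
$\gr(N_\G)$ and the Chen Lie algebra $\gr(N_\G/N''_\G)$ for connected $\G$.
For simply connected $\Delta_\G$, they also found the ring
$H^{\le 2}(N_\G,\Q)$ and the first cohomology jumping loci. They used these
invariants to exhibit a family of finitely presented groups $N_\G$ which
are not Artin groups.

Two questions arise, recorded by Chang and Ruffoni as Problems 1.1 and 1.2
in \cite{CR2}. Which graphs define isomorphic Bestvina-Brady groups? Which
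graphs define Bestvina-Brady groups that are right-angled Artin groups?
We answer both, by showing that the Lie algebras computed in \cite{PS}
are complete invariants.

\subsection{Edge twists and the classification}

The classification involves a single move.

\begin{definition}
\label{def:twist}
Let $\{u,w\}$ be an edge of $\G$, and let $V=X\sqcup Y\sqcup\{u,w\}$.
Suppose that whenever $x\in X$ and $y\in Y$ are adjacent, the set
$\{x,y,u,w\}$ is a clique. We then call $\tau=(X,Y,u,w)$ an \emph{edge twist}
of $\G$. The twisted graph $\G^\tau$ is obtained by replacing each edge
$\{x,u\}$ by $\{x,w\}$, and each edge $\{x,w\}$ by $\{x,u\}$, for all
$x\in X$. \emph{Twist equivalence} is the equivalence relation generated
by edge twists and graph isomorphisms.
\end{definition}

\begin{theorem}
\label{thm:main}
Let $\G$ and $\G'$ be finite connected graphs, $\kk$ a field, and $p$ a
prime. The following are equivalent.
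\begin{enumerate}
\item\label{m1} $\G$ and $\G'$ are twist equivalent.
\item\label{m2} $N_\G\cong N_{\G'}$.
\item\label{m3} The pro-$p$ completions of $N_\G$ and $N_{\G'}$ are isomorphic.
\item\label{m4} $\gr(N_\G)\otimes\kk\cong\gr(N_{\G'})\otimes\kk$, as graded
Lie algebras.
\item\label{m5} $\gr(N_\G/N''_\G)\otimes\kk\cong
\gr(N_{\G'}/N''_{\G'})\otimes\kk$, as graded Lie algebras.
\end{enumerate}
If $\Delta_\G$ and $\Delta_{\G'}$ are simply connected, these conditions
are also equivalent to:
\begin{enumerate}
\setcounter{enumi}{5}
\item\label{m6} $H^{\le2}(N_\G,\Q)\cong H^{\le2}(N_{\G'},\Q)$, as graded rings.
\end{enumerate}
\end{theorem}

An edge twist does not change the vertex set, so condition \eqref{m1} can
be tested by a finite search. Thus one can decide from $\G$ and $\G'$
whether $N_\G\cong N_{\G'}$.

The closest earlier results are in \cite{CR2}. When no edge joins $X$ to
$Y$, an edge twist is a Whitney twist along a separating edge. Chang and
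Ruffoni show that such twists preserve a finitely presented Bestvina-Brady
group, which therefore depends only on the cycle matroid of the graph.
They also show that the group does not determine this matroid, even for
highly connected graphs. Without finite presentability, the matroid does not
determine the group either, by an example of Lei; see
\cite[Remark 2.3]{CR2}. For right-angled Artin groups, the equivalence of
\eqref{m2} and \eqref{m3} is due to Kropholler and Wilkes \cite{KW}.

\subsection{Comparison with Artin groups}

A connected graph is \emph{dually chordal} if it has a spanning tree in
which every maximal clique induces a subtree; see \cite{BDCV} for
equivalent definitions. All Artin groups below have finitely many standard
generators.

\begin{theorem}
\label{thm:artin}
For a finite connected graph $\G$, the following are equivalent.
\begin{enumerate}
\item\label{a1} $N_\G$ is a right-angled Artin group.
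\item\label{a2} $N_\G$ is an Artin group.
\item\label{a3} $\gr(N_\G)\otimes\Q\cong\gr(G)\otimes\Q$, as graded Lie
algebras, for some Artin group $G$.
\item\label{a4} $\G$ is twist equivalent to a cone.
\item\label{a5} $\G$ is dually chordal.
\end{enumerate}
\end{theorem}

The failure of \eqref{a2} was proved in \cite[Theorem 1.5]{PS} for the
``extra-special'' triangulations of the disk. Chang and Ruffoni
characterized \eqref{a1} and \eqref{a2} when $\dim\Delta_\G=2$
\cite{CR1}, and proved \eqref{a5}$\Rightarrow$\eqref{a1} in general
\cite{CR2}. The new content of Theorem \ref{thm:artin} is the converse,
in all dimensions.

\subsection{Associated primes}

For $W\subset V$, let $L_W\subset\kk^V$ be the space of vectors supported
on $W$ whose coordinates add up to zero. If $\G$ is connected, then
$H_1(N_\G,\kk)=L_V$, and the derived subalgebra $\B_\G$ of
$\gr(N_\G/N''_\G)\otimes\kk$ is a module over $\Sym(L_V)$.

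Given $S\subset V$, a component $A$ of $\G\sm S$ is \emph{full} if every
vertex of $S$ has a neighbor in $A$. We call $S$ a \emph{minimal separator}
if there are at least two full components. Equivalently, $S$ is minimal
among the sets separating some given pair of vertices. Note that one
minimal separator may contain another.

\begin{theorem}
\label{thm:ass}
Let $\G$ be a finite connected graph. The associated primes of the
$\Sym(L_V)$-module $\B_\G$ are the ideals generated by the subspaces $L_S$,
where $S$ runs through the minimal separators of $\G$.
\end{theorem}

The minimal primes on this list come from the disconnecting sets that are
minimal under inclusion. These sets are the ones seen by the resonance
variety \cite[Theorem 1.4]{PS}, and by the Bieri-Neumann-Strebel invariant,
as used in \cite{CR1} and in Lei's work on automorphisms \cite{Lei}.
Our proof of Theorem \ref{thm:main} uses the embedded primes as well.

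\subsection{Organization of the paper}

In Section \ref{sec:twists} we show that edge twists preserve $N_\G$.

In Section \ref{sec:alex} we prove Theorem \ref{thm:ass}, and recover from
the Chen Lie algebra the subspaces attached to blocks and to minimal
separators.

The subspaces attached to maximal cliques need not be preserved by an
isomorphism. In Section \ref{sec:cliques} we correct the map on $H_1$ so
that they are.

In Section \ref{sec:whitney} we convert such a linear map into a sequence
of twists. This is a form of the $2$-isomorphism theorem of Vertigan and
Whittle \cite{VW}.

Theorems \ref{thm:main} and \ref{thm:artin} are proved in Sections
\ref{sec:main} and \ref{sec:artin}.

\section{Twists}
\label{sec:twists}

\subsection{Notation}

We write $\G_W$ for the subgraph induced on $W$, and identify components
with their vertex sets. The set of neighbors of $v$ is $\lk(v)$, and
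$\st(v)=\lk(v)\cup\{v\}$. The set of vertices outside $A$ having a neighbor
in $A$ is $\partial A$. A graph is \emph{$2$-connected} if it is connected,
has at least three vertices, and has no cut vertex. A \emph{block} is the
vertex set of a bridge or of a maximal $2$-connected subgraph.

Fix a field $\kk$, and regard $V$ as the standard basis of $\kk^V$. For
$\xi\in\kk^V$ and $A\subset V$, put $\xi(A)=\sum_{a\in A}\xi_a$. Clearly
$L_A\cap L_B=L_{A\cap B}$. If $|A|\ge2$, then $L_A\subset L_B$ if and only
if $A\subset B$.

Let $\cF$ be a family of nonempty sets. Split it into connected subfamilies,
two sets being linked when they meet, and let $W_1,\dots,W_r$ be the unions
of these subfamilies. Then
\begin{equation}
\label{eq:sum}
\sum_{f\in\cF}L_f=\bigoplus_j L_{W_j}
\qquad\text{and}\qquad
L_A\cap\sum_{f\in\cF}L_f=\bigoplus_j L_{A\cap W_j}.
\end{equation}
In particular, nonempty sets $A$ and $B$ meet if and only if
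$L_A+L_B=L_{A\cup B}$.

\subsection{Twisting subsets}

A \emph{twist} of a finite set $V$ is a quadruple $\tau=(X,Y,u,w)$ with
$u\ne w$ and $V=X\sqcup Y\sqcup\{u,w\}$. We allow $X$ or $Y$ to be empty.
Let $\sigma$ be the transposition of $u$ and $w$. A subset $e\subset V$ is
\emph{compatible} with $\tau$ if it misses $X$, or misses $Y$, or contains
$\{u,w\}$. For such a set, put $e^\tau=\sigma(e)$ if $e$ meets $X$, and
$e^\tau=e$ otherwise. This is the twisting operation on hypergraphs from
\cite{VW}.

We also denote by $\tau$ the linear involution of $\kk^V$ which sends
$x\in X$ to $u+w-x$ and fixes the other basis vectors. It is the identity
on $L_{V\sm X}$, equals $-\sigma$ on $L_{V\sm Y}$, and preserves $L_e$
whenever $u,w\in e$. Hence
\begin{equation}
\label{eq:tau}
\tau(L_e)=L_{e^\tau}\qquad\text{for every compatible set $e$.}
\end{equation}

Now let $\tau$ be an edge twist of a connected graph $\G$. Then $\G^\tau$
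is connected, $\tau$ is an edge twist of $\G^\tau$, and
$(\G^\tau)^\tau=\G$.

\begin{lemma}
\label{lem:cliquetwist}
The maximal cliques of $\G$ are compatible with $\tau$, and
$C\mapsto C^\tau$ is a bijection onto the maximal cliques of $\G^\tau$.
\end{lemma}

\begin{proof}
If a clique $C$ meets both $X$ and $Y$, then $C\cup\{u,w\}$ is a clique.
So a maximal clique $C$ is compatible, and $C^\tau$ is a clique of
$\G^\tau$. The same holds with the two graphs interchanged. Since $\tau$
is an involution, the claim follows from \eqref{eq:tau}.
\end{proof}

\subsection{Invariance of the group}

We use the presentation of Dicks and Leary \cite[Theorem 1]{DL}. If $\G$ is
connected, $N_\G$ has a generator $ab^{-1}$ for each directed edge $(a,b)$,
and a relator $e_1^n\cdots e_l^n$ for each closed directed edge path
$(e_1,\dots,e_l)$ and each $n\in\Z$. The next proof extends that of
\cite[Proposition 2.2]{CR2}. A similar telescoping argument is used in
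\cite{Lei} to construct automorphisms.

\begin{prop}
\label{prop:iso}
If $\tau$ is an edge twist of a connected graph $\G$, there is an
isomorphism $N_\G\to N_{\G^\tau}$ inducing $\tau\colon L_V\to L_V$ on
first homology.
\end{prop}

\begin{proof}
Define $p_n(v)\in G_{\G^\tau}$ by $p_n(v)=v^{-n}u^nw^n$ for $v\in X$, and
$p_n(v)=v^n$ otherwise. For an edge $\{a,b\}$ of $\G$, we find
\[
p_n(a)p_n(b)^{-1}=
\begin{cases}
a^nb^{-n}&\text{if $a,b\notin X$},\\
\sigma(a)^{-n}\sigma(b)^n&\text{if $a,b\notin Y$},\\
a^{-n}u^nw^nb^{-n}&\text{if $a\in X$, $b\in Y$}.
\end{cases}
\]
In each case, the letters involved span a clique of $\G^\tau$. Thus
$p_n(a)p_n(b)^{-1}=(p_1(a)p_1(b)^{-1})^n$. Under the assignment
$ab^{-1}\mapsto p_1(a)p_1(b)^{-1}$, every relator therefore telescopes to
$1$. We obtain a homomorphism $N_\G\to N_{\G^\tau}$ inducing $\tau$.

The same construction gives a homomorphism in the opposite direction.
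Both composites fix the generators of the first two kinds. These generate
the group, since a generator of the third kind equals
$(au^{-1})(ub^{-1})$.
\end{proof}

\begin{lemma}
\label{lem:blocks}
Suppose the blocks of two connected graphs can be matched so that
corresponding blocks are twist equivalent. Then the graphs are twist
equivalent.
\end{lemma}

\begin{proof}
Consider a wedge $\G_1\vee\G_2$ of connected graphs at a vertex $u$, and let
$w$ be a neighbor of $u$ in $\G_1$. Taking $X$ to be the vertex set of
$\G_2\sm\{u\}$ gives an edge twist which reattaches $\G_2$ at $w$. Hence the
twist class of a wedge is independent of the base points.

An edge twist of $\G_1$ extends to the wedge: put the remaining vertices in
$X$ if the base point lies in $X$, and in $Y$ otherwise. So the wedge is a
well-defined, commutative and associative operation on twist classes.
Finally, a connected graph is an iterated wedge of its blocks.
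\end{proof}

\begin{example}
Let $\G$ have vertices $1,\dots,8$, with $i$ adjacent to $j$ when
$0<|i-j|\le3$. This graph is $3$-connected, and is not a cone. Take $u=4$,
$w=5$, $X=\{6,7,8\}$ and $Y=\{1,2,3\}$. The only edge from $X$ to $Y$ is
$\{3,6\}$, so this is an edge twist. It replaces $\{5,8\}$ by $\{4,8\}$,
producing a cone with apex $4$.
\end{example}

\section{The infinitesimal Alexander invariant}
\label{sec:alex}

In this section, $\G$ is connected. Write
$\CC_\G=\gr(N_\G/N''_\G)\otimes\kk$.

\subsection{The Chen Lie algebra}
\label{ss:chen}

Let $\HH_\G$ be the Lie algebra over $\kk$ generated by $V$, with relations
$[a,b]=0$ for the edges $\{a,b\}$. By \cite[Proposition 4.2 and Theorems
5.1, 5.2, 5.6]{PS}, the inclusion $N_\G\subset G_\G$ gives identifications
of graded Lie algebras
\[
\gr(N_\G)\otimes\kk=L_V\oplus\HH'_\G\subset\HH_\G,
\qquad
\CC_\G=L_V\oplus\HH'_\G/\HH''_\G\subset\HH_\G/\HH''_\G.
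\]
Both are generated in degree one. Thus $\B_\G=\HH'_\G/\HH''_\G$, and
$\CC_\G$ is the maximal metabelian quotient of $\gr(N_\G)\otimes\kk$.

The action of $P=\Sym(L_V)$ on $\B_\G$ is the restriction of an action of
the polynomial ring $R=\kk[V]$. By \cite[Proposition 4.4]{PS}, the
$R$-module $\B_\G$ is presented by alternating symbols $[a,b]$, for
$a,b\in V$, which vanish on edges and satisfy
\begin{equation}
\label{eq:jacobi}
a[b,c]+b[c,a]+c[a,b]=0.
\end{equation}

This module is graded by the monomials of $R$, and its graded pieces have
a known description; compare \cite{PS-artin,AFRSS}. Let $m$ be a monomial
with support $W$. By \eqref{eq:jacobi}, there is a linear map
\[
\beta_m\colon L_W\to\B_\G,\qquad a-b\mapsto \frac{m}{ab}\,[a,b]\quad(a\ne b),
\]
whose image is the piece of multidegree $m$. We have
$v\beta_m(\xi)=\beta_{vm}(\xi)$. Moreover, $\beta_m(\xi)=0$ if $\xi(A)=0$
for every component $A$ of $\G_W$.

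\subsection{Proof of Theorem \ref{thm:ass}}

Let $S$ be a minimal separator, and put $\q_S=L_SP$. Since $S\ne\emptyset$,
the projection $L_V\to\kk^{V\sm S}$ is onto, with kernel $L_S$. Hence
$R/(S)=P/\q_S$, and $\q_S$ is prime. For a component $A$ of $\G\sm S$,
with indicator function $1_A$, define
\[
\theta_{S,A}\colon\B_\G\to R/(S),\qquad
[a,b]\mapsto(1_A(a)-1_A(b))\,ab.
\]
The relations are respected, so $\theta_{S,A}$ is a well-defined $R$-linear
map. It preserves multidegrees, and
$\theta_{S,A}(\beta_m(\xi))=\xi(A)\,m$. We claim that these maps give an
embedding
\begin{equation}
\label{eq:embed}
\B_\G\hookrightarrow\bigoplus_{S,A}P/\q_S.
\end{equation}

Suppose $\beta_m(\xi)\ne0$. Among the sets containing the support of $m$,
choose $W$ maximal such that $\xi(A)\ne0$ for some component $A$ of $\G_W$.
There are at least two such components, because $\xi(V)=0$. Each of them is
full for $S=V\sm W$, since a vertex of $S$ with no neighbor in $A$ could be
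added to $W$. So $S$ is a minimal separator, and
$\theta_{S,A}(\beta_m(\xi))\ne0$. This proves the claim. Consequently,
every associated prime of $\B_\G$ over $P$ is one of the $\q_S$.

Conversely, given $S$, pick $a$ and $b$ in distinct full components $A$
and $B$, and let $m=\prod_{v\notin S}v$. Every $s\in S$ joins $A$ to $B$,
and so annihilates $\beta_m(a-b)$. On the other hand, $\theta_{S,A}$ takes
$\beta_m(a-b)$ to a nonzero element of the domain $P/\q_S$. Hence the
annihilator of $\beta_m(a-b)$ in $P$ is exactly $\q_S$. \qed

\subsection{Blocks and components}

For a prime $\q\subset P$, let $K(\q)$ be the kernel of the composite
\[
\ext L_V\xrightarrow{\ [\ ,\ ]\ }\B_\G\longrightarrow(\B_\G)_\q.
\]
This subspace depends only on $\q$ and the graded Lie algebra $\CC_\G$.
Write $\omega_{ab}$ for the coefficient of $a\wedge b$ in
$\omega\in\ext L_V\subset\ext\kk^V$. Localizing \eqref{eq:embed}, we see that
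$\omega\in K(\q)$ if and only if $\omega_{ab}=0$ whenever $a$ and $b$ lie in
distinct components of $\G\sm T$, for some minimal separator $T$ with
$\q_T\subset\q$.

\begin{lemma}
\label{lem:K}
\begin{enumerate}
\item $K(0)=\bigoplus_D\ext L_D$, where $D$ runs through the blocks of $\G$.
\item If $\G$ is $2$-connected and $S$ is a minimal separator, the image of
$K(\q_S)$ in $\ext(L_V/L_S)=\ext\kk^{V\sm S}$ is $\bigoplus_A\ext\kk^A$,
where $A$ runs through the components of $\G\sm S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The minimal separators with $\q_T=0$ are the cut vertices. So $K(0)$
consists of those $\omega\in\ext L_V$ of the form $\sum_D\omega_D$, with
$\omega_D\in\ext\kk^D$. Contraction with the functional $\xi\mapsto\xi(V)$
kills $\omega$, and maps $\ext\kk^D$ to $L_D$ with kernel $\ext L_D$. Since
$L_V=\bigoplus_DL_D$, each $\omega_D$ lies in $\ext L_D$.

(ii) Here $\q_T\subset\q_S$ means $T\subset S$. Taking $T=S$ gives one
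inclusion. For the other, choose $s\in\partial A$. The set
$(A\cup\{s\})\sm T$ induces a connected graph for every $T\subset S$. Thus
$K(\q_S)$ contains $\ext L_{A\cup\{s\}}$, which maps onto $\ext\kk^A$.
\end{proof}

\begin{prop}
\label{prop:canonical}
Let $\G$ and $\G'$ be connected, and let $\phi\colon L_V\to L_{V'}$ be the
degree one part of a graded Lie algebra isomorphism $\CC_\G\to\CC_{\G'}$.
\begin{enumerate}
\item There is a bijection $D\mapsto D'$ between the blocks with at least
three vertices, such that $\phi(L_D)=L_{D'}$ and
$\CC_{\G_D}\cong\CC_{\G'_{D'}}$. In particular, $\G$ is $2$-connected if and
only if $\G'$ is.
\item If the graphs are $2$-connected, there is a bijection $S\mapsto S'$
between their minimal separators, such that $\phi(L_S)=L_{S'}$. For each
$S$, there is a bijection $A\mapsto A'$ between the components of
$\G\sm S$ and $\G'\sm S'$ with at least two vertices, such that
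$\phi(L_{S\cup A})=L_{S'\cup A'}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E=\bigoplus E_i$ be a vector space, and $K=\bigoplus\ext E_i$. Ranks of
alternating tensors add under direct sums. So if $0\ne y\wedge z\in K$,
then $y$ and $z$ lie in a single $E_i$. Hence the summands $E_i$ of
dimension at least two are determined by $K$: they are the maximal
subspaces $Z$ with $0\ne\ext Z\subset K$.

Applied to Lemma \ref{lem:K}(i), this remark gives the bijection in (i).
Since $\HH_{\G_D}$ is a retract of $\HH_\G$, the subalgebra of $\CC_\G$
generated by $L_D$ is $\CC_{\G_D}$, and (i) follows. The first bijection in
(ii) comes from Theorem \ref{thm:ass}. The second comes from the same
remark and Lemma \ref{lem:K}(ii), because $L_{S\cup A}$ is the preimage of
$\kk^A$ in $L_V$.
\end{proof}

\section{From separators to cliques}
\label{sec:cliques}

In this section, all graphs are $2$-connected. Proposition
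\ref{prop:canonical} says nothing about the isolated vertices of
$\G\sm S$. To deal with them, we use the domination relation, familiar from
the study of automorphisms of $G_\G$ \cite{Se}.

\subsection{Domination}

We first note a standard source of minimal separators. If $A$ is a
component of $\G\sm\st(v)$, then $\partial A\subset\lk(v)$ is a minimal
separator: both $A$ and the component containing $v$ are full. Likewise, if
$A$ is a component of $\G\sm S$ for a minimal separator $S$, then
$\partial A$ is a minimal separator.

Let $\cS(\G)$ consist of $V$, the minimal separators $S$, and the sets
$S\cup A$, where $A$ is a component of $\G\sm S$ with $|A|\ge2$. All these
sets have at least two elements. For $x\in V$, put
\[
U_x=\{v\in V\mid\lk(x)\subset\st(v)\}.
\]

\begin{lemma}
\label{lem:dom}
The members of $\cS(\G)$ containing $x$ have intersection $U_x$. Those
containing $\st(x)$ have intersection $U_x\cup\lk(x)$.
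\end{lemma}

\begin{proof}
Let $v\in U_x$. If $x$ lies in a minimal separator $S$, then $\st(v)$ meets
two components of $\G\sm S$, and so $v\in S$. If $x$ lies in a component $A$
with $|A|\ge2$, then $\st(v)$ meets $A$, and so $v\in S\cup A$. Thus every
member containing $x$ contains $U_x$.

Now let $v\notin U_x$. Pick $s\in\lk(x)\sm\st(v)$, and let $A$ be the
component of $\G\sm\st(v)$ containing $s$. If $|A|\ge2$, then
$A\cup\partial A$ is a member containing $x$ but not $v$. If $A=\{s\}$, then
$\partial A$ is such a member. If in addition $v\notin\lk(x)$, then $A$
contains both $s$ and $x$, so the member $A\cup\partial A$ contains $\st(x)$.
\end{proof}

In particular, the relation ``$x\le v$ if $v\in U_x$'' is a preorder on $V$.

\subsection{Correcting an isomorphism}

\begin{prop}
\label{prop:correct}
Suppose $\CC_\G\cong\CC_{\G'}$. Then there are a linear isomorphism
$\psi\colon L_V\to L_{V'}$, a bijection $S\mapsto S'$ of minimal separators,
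and a bijection $C\mapsto C'$ of maximal cliques, such that
$\psi(L_S)=L_{S'}$ and $\psi(L_C)=L_{C'}$.
\end{prop}

\begin{proof}
Proposition \ref{prop:canonical} gives $\phi\colon L_V\to L_{V'}$ and a
bijection $e\mapsto e'$ from $\cS(\G)$ to $\cS(\G')$ with
$\phi(L_e)=L_{e'}$. This bijection and its inverse preserve inclusions.

\emph{Matching the isolated vertices.}
For a minimal separator $S$, let $I_S$ be the set of isolated vertices of
$\G\sm S$, and let $J_S=\{x\mid\lk(x)=S\}$. The space $L_{V\sm I_S}$ is the
sum of $L_S$ and the spaces $L_{S\cup A}$ with $|A|\ge2$. Hence
\begin{equation}
\label{eq:IS}
\phi(L_{V\sm I_S})=L_{V'\sm I_{S'}},
\end{equation}
and $|I_S|=|I_{S'}|$. The link of a vertex in $I_S$ is a minimal separator,
and every vertex of $S$ has a neighbor outside $S$. So $I_S$ is the disjoint
union of the sets $J_T$, over the minimal separators $T\subset S$. By
induction, $|J_S|=|J_{S'}|$. Fix bijections $J_S\to J_{S'}$, written
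$x\mapsto x'$.

Let $x\in J_S$. Then $x\in U_y$ for all $y\in I_S$. By Lemma \ref{lem:dom},
a member $e\in\cS(\G)$ contains $x$ if and only if it meets $I_S$, that is,
$L_e\not\subset L_{V\sm I_S}$. In view of \eqref{eq:IS}, we have $x\in e$ if
and only if $x'\in e'$. Using Lemma \ref{lem:dom} again, we get
\begin{equation}
\label{eq:U}
\phi(L_{U_x})=L_{U_{x'}}\qquad\text{and}\qquad
\phi(L_{U_x\cup S})=L_{U_{x'}\cup S'}.
\end{equation}

\emph{Lifting the matching.}
Pick $s\in S$ and $s'\in S'$. We claim there are $\tilde x\in\kk^{U_x}$,
with coordinate sum $1$, and $c\in\kk^\times$, such that
\begin{equation}
\label{eq:lift}
c\,\phi(\tilde x-s)\equiv x'-s'\pmod{L_{S'}}.
\end{equation}
Put $\xi=\phi^{-1}(x'-s')\in L_{U_x\cup S}$. Suppose first there is
$z\in U_x\cap S$. Then $\xi$ is congruent modulo $L_S$ to some
$\eta\in L_{U_x}$, and we take $\tilde x=z+\eta$ and $c=1$.

Suppose instead $U_x\cap S=\emptyset$, so that
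$L_{U_x}+L_S\ne L_{U_x\cup S}$. By \eqref{eq:U}, the sets $U_{x'}$ and $S'$
are disjoint too, and thus $x'-s'\notin L_{U_{x'}}+L_{S'}$. Hence
$\xi\notin L_{U_x}+L_S$, which means that $c=\xi(U_x)$ is nonzero. We take
$\tilde x=c^{-1}\xi|_{U_x}$. This proves the claim.

\emph{The correction.}
Define $g\colon\kk^V\to\kk^V$ by $g(x)=\tilde x$ for $x\in\bigcup_SJ_S$, and
$g(v)=v$ for the other vertices. Then $g$ preserves coordinate sums, and
$g(v)\in\kk^{U_v}$ for all $v$. Hence $g(L_e)\subset L_e$ for all
$e\in\cS(\G)$, and $g$ is block triangular with respect to the equivalence
classes of the preorder $\le$.

The class of $x\in J_S$ is $J_S$. Indeed, suppose $v\le x\le v$. Then
$\lk(v)\subset S\cup\{x\}$, so $v$ does not have neighbors in two components
of $\G\sm S$. Thus $v\notin S$, and it follows that $\lk(v)=S$.

By \eqref{eq:IS}, the map $\phi$ induces an isomorphism of quotient spaces
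$\kk^{I_S}\to\kk^{I_{S'}}$. By \eqref{eq:lift}, it sends $\tilde x|_{I_S}$
to a nonzero multiple of $x'$. So the vectors $\tilde x|_{I_S}$, for
$x\in J_S$, are independent. They are supported on $U_x\cap I_S=J_S$.
Therefore all diagonal blocks of $g$ are invertible, and so is $g$.

Set $\psi=\phi\circ g|_{L_V}$. Then $\psi(L_e)=L_{e'}$ for $e\in\cS(\G)$.
For $x\in J_S$, we also have $\psi(L_{\st(x)})=L_{\st(x')}$, by
\eqref{eq:lift} and the fact that $g(s)-s\in L_S$. If $x\in I_S$, then
$x\in J_T$ for some $T\subset S$, and $L_{S\cup\{x\}}=L_S+L_{\st(x)}$.
Consequently, for each $S$ there is a bijection $A\mapsto A'$ between
\emph{all} components of $\G\sm S$ and of $\G'\sm S'$, with
$\psi(L_{S\cup A})=L_{S'\cup A'}$.

\emph{Cliques.}
Choose a component $A_S$ for each minimal separator $S$, and form the set
$\bigcap_S(S\cup A_S)$. It is a clique, since any two non-adjacent vertices
are separated by a minimal separator. Conversely, every clique lies in such
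a set. Hence the spaces $L_C$, for $C$ a maximal clique, are the maximal
ones among the spaces $\bigcap_SL_{S\cup A_S}$. The map $\psi$ matches these
with their counterparts for $\G'$.
\end{proof}

\section{Twisting families of sets}
\label{sec:whitney}

Vertigan and Whittle \cite{VW} extended Whitney's $2$-isomorphism theorem
\cite{Wh} from graphs and matroids to hypergraphs and polymatroids. We need
the following linear form of their result. To keep the paper
self-contained, we give a direct proof.

\begin{theorem}
\label{thm:VW}
Let $V$ and $V'$ be nonempty finite sets, and let $\cH$ be a family of
subsets of $V$, each with at least two elements. Let
$\phi\colon L_V\to L_{V'}$ be a linear isomorphism such that, for each
$e\in\cH$, we have $\phi(L_e)=L_{e'}$ for some $e'\subset V'$. Then there
are twists $\tau_1,\dots,\tau_r$ of $V$ and a bijection $\pi\colon V\to V'$
such that, for every $e\in\cH$, the set $e^{\tau_1\cdots\tau_{i-1}}$ is
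compatible with $\tau_i$ for all $i$, and $\pi(e^{\tau_1\cdots\tau_r})=e'$.
\end{theorem}

\subsection{Indecomposable summands}

We view $(L_V;(L_e)_{e\in\cH})$ as a vector space with an indexed system of
subspaces. Such systems are representations of a star-shaped quiver, so the
Krull-Schmidt theorem applies to them.

\begin{lemma}
\label{lem:KS}
For any family $\cH$ of subsets of $V$, there are sets $V_i\subset V$ with
$|V_i|\ge2$, such that $L_V=\bigoplus_iL_{V_i}$,
$L_e=\bigoplus_iL_{e\cap V_i}$ for all $e\in\cH$, and
\begin{equation}
\label{eq:nocut}
L_{V_i\sm\{c\}}=\sum_{e\in\cH,\ c\notin e}L_{e\cap V_i}
\qquad\text{for all $c\in V_i$}.
\end{equation}
The summands $(L_{V_i};(L_{e\cap V_i})_{e\in\cH})$ are indecomposable.
\end{lemma}

\begin{proof}
Suppose \eqref{eq:nocut} fails for $V$ itself at some $c$. By
\eqref{eq:sum}, $V$ is the union of two proper subsets $A$ and $B$, with
$A\cap B=\{c\}$, such that each $e$ avoiding $c$ lies in $A$ or in $B$. Then
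$L_V=L_A\oplus L_B$ and $L_e=L_{e\cap A}\oplus L_{e\cap B}$ for every
$e\in\cH$. Induction on $|V|$ gives the decomposition.

By \eqref{eq:nocut}, an endomorphism of a summand multiplies each
coordinate functional on $L_{V_i}$ by a scalar. Up to scale, the only linear
relation among these functionals is that their sum vanishes. So the scalars
agree, and the endomorphism is scalar.
\end{proof}

\subsection{Proof of Theorem \ref{thm:VW}}

Fix $V$ and $V'$, and suppose $(\cH,\phi)$ is a counterexample with $|\cH|$
as large as possible. Clearly $|V|\ge2$. We get another such counterexample
by replacing $\phi$ with any isomorphism having the same effect on the
spaces $L_e$. By \eqref{eq:tau}, we also get one by passing to
$(\cH^\tau,\phi\tau)$, where $\tau$ is compatible with all members of $\cH$.
Each property proved below holds for every maximal counterexample, and so
persists under these operations.

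By maximality, every $W\subset V$ with $|W|\ge2$ for which $\phi(L_W)$ has
the form $L_{W'}$ is a member of $\cH$. Let $\Theta$ be the graph on $V$
whose edges are the two-element members $e$, and let $\Theta'$ be the graph
on $V'$ with edges $e'$. Cycles correspond to minimal dependent sets of
lines $L_e$, so the bijection of edges preserves cycles in both directions.
We record three consequences.

\begin{itemize}
\item[(a)] $V\in\cH$. If $e,f\in\cH$ and $|e\cap f|\ge2$, then $e\cap f$ and
$e\cup f$ are in $\cH$.
\item[(b)] If $\Theta_W$ is $2$-connected, then $W\in\cH$.
\item[(c)] If a path in $\Theta$ meets a member $e$ exactly in its two ends,
then these ends are adjacent.
\end{itemize}

For (a), note that $|e'\cap f'|\ge2$ as well. For (b), any two edges of
$\Theta_W$ lie on a cycle of $\Theta_W$, so the image edges form a connected
graph. For (c), let $W$ be the vertex set of the path, and $a,b$ its ends.
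Then $L_e\cap L_W=L_{\{a,b\}}$, and by \eqref{eq:sum} the image of this line
has the form $L_{\{a',b'\}}$.

\medskip
\noindent\emph{Step 1. Every member induces a connected subgraph of $\Theta$.}

Apply Lemma \ref{lem:KS} to both families. By the Krull-Schmidt theorem, we
may choose $\phi$ so that it matches the summands. Then each $V_i$ is a
member, and by (a) so is each $e\cap V_i$ with at least two elements. It
suffices to show that $L_e$ is spanned by the edges of $\Theta_e$, for
members $e\subset V_i$.

We use induction on $|e|$, and may assume $|e|\ge3$. Let $Z$ be the span of
those edges, and suppose $Z\ne L_e$. Then $L_{e\sm\{c\}}\not\subset Z$ for
some $c\in e$. By \eqref{eq:nocut}, there is a family $\cF$ of members
avoiding $c$ with
\[
L_e\cap\sum_{f\in\cF}L_f\not\subset Z.
\]
Choose $\cF$ minimal. By \eqref{eq:sum}, applied in $V$ and in $V'$, both
$\cF$ and its image are connected families. So $W=\bigcup\cF$ is a member.
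Then $e\cap W$ is a member smaller than $e$, with
$L_{e\cap W}\not\subset Z$. This contradicts the induction hypothesis.

\medskip
Thus $\Theta$ is connected, and so is each $\Theta'_{e'}$. The blocks $D$ of
$\Theta$ are members, and the sets $D'$ are the blocks of $\Theta'$. Call a
member \emph{saturated} if it contains every block that it meets in at least
two vertices. For a member $f$, the union of the blocks containing an edge
of $\Theta_f$ is a member, by (a). It is the least saturated member
containing $f$.

\medskip
\noindent\emph{Step 2. Let $M$ be a saturated member. A twist $(X,Y,u,w)$ of
$M$ compatible with all members contained in $M$ extends to a twist of $V$
compatible with all members.}

Each component $Q$ of $\Theta\sm M$ is attached to exactly one vertex of
$M$. Enlarge $X$ to $\tilde X$ by adding the components attached in $X$,
and also those components $Q$ attached at $u$ or $w$ for which some member
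not containing $\{u,w\}$ meets both $Q$ and $X$. Add the other components to
$Y$, obtaining $\tilde Y$.

Let $f$ be a member which meets $\tilde X$ and avoids, say, $w$. We must
show that $f$ misses $\tilde Y$. This is clear if $f$ misses $M$, since $f$
is connected. Otherwise $f$ contains the attaching vertex of each component
that it meets.

If $f$ meets $X$, then $f\cap M$ misses $Y$, by (a) and compatibility. The
definition of $\tilde X$ then shows that $f$ misses $\tilde Y$.

If $f$ misses $X$, then it meets a component $Q\subset\tilde X$ attached at
$u$. There is a member $h$ which meets $Q$ and $X$, contains $u$, and avoids
$w$. The edges from $u$ to $Q$ lie in a single block $D\subset Q\cup\{u\}$,
and each of $f$ and $h$ contains such an edge. So $f\cup D\cup h$ is a member
meeting $X$ and avoiding $w$. By the previous case, it misses $\tilde Y$.

\medskip
\noindent\emph{Step 3. The graph $\Theta$ is chordal.}

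Suppose $C=\{v_1,\dots,v_k\}$ induces a cycle, with $k\ge4$ and edges
$c_i=\{v_{i-1},v_i\}$, indices taken modulo $k$. The edges $c_i'$ form a
cycle too. Comparing the linear relations given by the two cycles, we see
that $\phi$ takes the vectors $v_i-v_{i-1}$ to the coherently oriented edges
of the second cycle, up to a common scalar.

If a path in $C$ of length $l$, with $2\le l\le k-2$, were carried to a
path, its ends would therefore form a member. This would be a chord, so
there is no such path. In particular, no two edges are consecutive in both
cycles, which forces $k\ge5$. Moreover, by (a), (b) and Step 1, a member
with at least three vertices in $C$ contains $C$.

Let $B$ be the block containing $C$. By (c) and $2$-connectedness, the
neighbors in $C$ of any component of $\Theta_{B\sm C}$ are the two ends of
some $c_i$. Let $B_i$ be the union of $c_i$ and the components attached to
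it. Then $\Theta_{B_i}$ is an edge or is $2$-connected, so $B_i$ is a member.

Choose $i$ and $j$ with $c_i'$ and $c_j'$ consecutive. Then $c_i$ and $c_j$
are not consecutive. Consider the twist of $B$ given by
\[
u=v_i,\qquad w=v_j,\qquad X=(B_{i+1}\cup\dots\cup B_j)\sm\{u,w\}.
\]
Suppose a member $f\subset B$ meets $X$ and $Y$ and avoids, say, $w$. Being
connected, $f$ contains an edge at $u$ in each of $B_i$ and $B_{i+1}$. The
member $f\cup B_i\cup B_{i+1}$ has at least three vertices in $C$, and so
contains $C$. Hence $f$ contains $u$ and $k-3\ge2$ other vertices of $C$.
Thus $f\supset C$, a contradiction.

By Step 2, we may perform this twist. Afterwards $C$ still induces a
$k$-cycle, but the edges corresponding to $c_i'$ and $c_j'$ meet at $u$.
We have just seen that this is impossible.

\medskip
\noindent\emph{Step 4. Every block of $\Theta$ is complete.}

Given an edge $\{u,w\}$, with image $\{u',w'\}$, scale $\phi$ so that
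$\phi(u-w)=u'-w'$. A common neighbor $z$ of $u$ and $w$ gives a triangle,
with image $\{u',w',z'\}$, and distinct $z$ give distinct $z'$. According as
$\{z,u\}'$ contains $u'$ or $w'$, we have
\begin{equation}
\label{eq:type}
\phi(z-u)=z'-u'\qquad\text{or}\qquad\phi(z-u)=w'-z'.
\end{equation}
Call this alternative the \emph{type} of $z$. Subtracting, we see that two
common neighbors are adjacent if and only if they have the same type.

Suppose a block $B$ is not complete. By chordality, if two neighbors of a
vertex $u$ in $B$ are joined by a shortest path in $B\sm\{u\}$, then all
vertices of the path are adjacent to $u$. So the link in $B$ of every vertex
is connected. Some link is not complete, and hence $B$ contains an edge
$\{u,w\}$ with two non-adjacent common neighbors $x$ and $y$.

By (b) and (c), applied to $\{x,y,u,w\}$, the vertices $x$ and $y$ lie in
distinct components of $\Theta_{B\sm\{u,w\}}$. Let $X$ be the component of
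$x$, and $Y$ the union of the others.

Suppose a member $f\subset B$ meets $X$ and $Y$ and avoids, say, $w$. Then
$f$ contains $u$ and a neighbor of $u$ in each of $X$ and $Y$. Join these
neighbors to $w$ by paths in the link of $u$ in $B$. Add to $f$, one at a
time, the triangles formed by $u$ and the edges of these paths, stopping
just before $w$. By (a), we obtain a member which avoids $w$ and contains
common neighbors $x_1\in X$ and $y_1\in Y$ of $u$ and $w$. Intersecting with
$\{x_1,y_1,u,w\}$ shows that $\{x_1,y_1,u\}$ is a member. But $x_1$ and $y_1$
have different types, so the edges $\{x_1,u\}'$ and $\{y_1,u\}'$ are
disjoint. They cannot both lie in a three-element set.

So no such $f$ exists, and by Step 2 we may perform the twist $(X,Y,u,w)$.
It changes the type of $x$, preserves that of $y$, and leaves $x$ and $y$
non-adjacent. This is a contradiction.

\medskip
\noindent\emph{Step 5. The graph $\Theta$ has only one block.}

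Suppose not, and let $M$ be a minimal saturated member which is not a block.
If a member $f\subset M$ does not lie in a block, then by minimality it
contains an edge of every block in $M$. It therefore contains every cut
vertex of $\Theta_M$.

Since $\Theta'_{M'}$ is connected, there are distinct blocks $D,E\subset M$
such that $D'$ meets $E'$. Suppose $D\cap E=\emptyset$. Let $u\in D$ and
$w\in E$ be the ends of a shortest path from $D$ to $E$; both are cut
vertices of $\Theta_M$. Let $X$ be the component of $\Theta_{M\sm\{u\}}$
containing $D\sm\{u\}$, and put $Y=M\sm(X\cup\{u,w\})$. Each block in $M$
misses $X$ or $Y$, and each member in $M$ not lying in a block contains $u$
and $w$. So Step 2 applies to this twist, which fixes $E$ and moves $D$ to a
block containing $w$.

We may thus assume that $D\cap E=\{c\}$ and $D'\cap E'=\{c'\}$. Since $D$ is
complete, its edges at $c$ span $L_D$. So one of them, say $\{a,c\}$, has an
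image $\{a',c'\}$ containing $c'$. Choose $\{b,c\}\subset E$, with image
$\{b',c'\}$, in the same way. By Step 1, we may rescale $\phi$ independently
on the blocks, and so arrange that $\phi(a-c)=a'-c'$ and $\phi(b-c)=b'-c'$.
Then $\{a,b\}$ is an edge of $\Theta$, which is impossible as $D\ne E$.

\medskip
We conclude that $\Theta$ is complete. Fix an edge $\{u,w\}$; all other
vertices have the same type. After interchanging $u'$ and $w'$ and changing
the sign of $\phi$ if necessary, the first formula in \eqref{eq:type} holds
for all $z\in V$. The bijection $z\mapsto z'$ then takes each member $e$ to
$e'$. So $(\cH,\phi)$ is not a counterexample after all. \qed

\section{The classification}
\label{sec:main}

\subsection{Compatible twists}

Let $\cH(\G)$ be the family of all maximal cliques and minimal separators
of $\G$. The next lemma keeps the twists of Theorem \ref{thm:VW} within
families of this form.

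\begin{lemma}
\label{lem:compatible}
Let $\G$ be $2$-connected, and let $\tau=(X,Y,u,w)$ be compatible with all
members of $\cH(\G)$. Then there is a $2$-connected graph $\G_1$ on $V$,
twist equivalent to $\G$, whose maximal cliques and minimal separators are
the images of those of $\G$ under $e\mapsto e^\tau$.
\end{lemma}

\begin{proof}
If $X=\emptyset$, take $\G_1=\G$. If $Y=\emptyset$, then $e^\tau=\sigma(e)$
whenever $|e|\ge2$, and we take $\G_1=\sigma(\G)$. So assume $X$ and $Y$ are
nonempty.

An edge from $X$ to $Y$ lies in a maximal clique, which by compatibility
contains $u$ and $w$. Suppose $u$ and $w$ are not adjacent. Then there are
no such edges. By $2$-connectedness, there is a path from $u$ to $w$ with
interior in $X$, and another with interior in $Y$. A minimal separator
separating $u$ from $w$ must meet both, contradicting compatibility.

Hence $\tau$ is an edge twist, and we take $\G_1=\G^\tau$. The claim about
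cliques is Lemma \ref{lem:cliquetwist}. By Proposition \ref{prop:iso},
$\tau$ is the degree one part of an isomorphism $\CC_\G\to\CC_{\G^\tau}$.
The remaining claims follow from Proposition \ref{prop:canonical} and
\eqref{eq:tau}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We first prove \eqref{m5}$\Rightarrow$\eqref{m1}. Suppose the graphs are
$2$-connected. Proposition \ref{prop:correct} allows us to apply Theorem
\ref{thm:VW} to $\cH(\G)$ and $\psi$. By Lemma \ref{lem:compatible}, used
repeatedly, the resulting twists take the maximal cliques of $\G$ to those
of a twist equivalent graph. The bijection $\pi$ takes the maximal cliques
of that graph onto those of $\G'$, and so is a graph isomorphism.

In general, Proposition \ref{prop:canonical}(i) and the case just treated
match the $2$-connected blocks of $\G$ and $\G'$ up to twist equivalence.
The numbers of bridges agree, since $\dim L_V=\sum_D\dim L_D$. Now apply
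Lemma \ref{lem:blocks}.

The implication \eqref{m1}$\Rightarrow$\eqref{m2} is Proposition
\ref{prop:iso}. Clearly \eqref{m2} implies \eqref{m3}, \eqref{m4} and
\eqref{m6}, and \eqref{m4} implies \eqref{m5} by \S\ref{ss:chen}.

Pro-$p$ completion is exact on finitely generated nilpotent groups. So the
graded Lie algebra of the closed lower central series of the pro-$p$
completion of $N_\G$ is $\gr(N_\G)\otimes\Z_p$. Thus \eqref{m3} implies
\eqref{m4} over $\mathbb{F}_p$, and hence \eqref{m1}.

Finally, if $\Delta_\G$ is simply connected, then $N_\G$ is $1$-formal
\cite[Proposition 6.1]{PS}. Hence $\gr(N_\G)\otimes\Q$ is the rational
holonomy Lie algebra, which depends only on the ring $H^{\le2}(N_\G,\Q)$.
So \eqref{m6} implies \eqref{m4} over $\Q$, and hence \eqref{m1}. \qed

\subsection{Rigid graphs}

Many graphs admit only trivial edge twists, and are therefore determined by
their Bestvina-Brady groups.

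\begin{corollary}
Let $\G$ be connected. Suppose that, for every edge $e$, the graph obtained
by deleting both ends of $e$ is connected, and the maximal cliques
containing $e$ have at most three vertices in common. If
$N_\G\cong N_{\G'}$ for a finite graph $\G'$, then $\G\cong\G'$.
\end{corollary}

\begin{proof}
The graph $\G'$ is connected, since $N_{\G'}$ is finitely generated. Let
$\tau=(X,Y,u,w)$ be an edge twist of $\G$. By Lemma \ref{lem:cliquetwist} and
the second hypothesis, no edge joins $X$ to $Y$. By the first hypothesis,
$X$ or $Y$ is empty. So $\G^\tau\cong\G$, and Theorem \ref{thm:main} applies.
\end{proof}

The hypotheses hold, for instance, when $\G$ is $3$-connected and has no
$4$-clique, or when $\Delta_\G$ triangulates a closed connected manifold of
dimension at least two.

\section{Comparison with Artin groups}
\label{sec:artin}

\subsection{Proof of Theorem \ref{thm:artin}}

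Recall from \cite[Example 2.5]{PS} that the cone on a graph $\Lambda$ has
Bestvina-Brady group $G_\Lambda$. With Proposition \ref{prop:iso}, this gives
\eqref{a4}$\Rightarrow$\eqref{a1}. The implications
\eqref{a1}$\Rightarrow$\eqref{a2}$\Rightarrow$\eqref{a3} are trivial.

\eqref{a3}$\Rightarrow$\eqref{a4}. By \cite[Lemma 11.11]{DPS}, which rests on
\cite[Theorem 16.10]{KM}, the Malcev Lie algebra of an Artin group $G$ is
filtered isomorphic to that of a right-angled Artin group $G_\Lambda$.
Passing to associated graded Lie algebras, we get
$\gr(G)\otimes\Q\cong\gr(G_\Lambda)\otimes\Q$. By Theorem \ref{thm:main},
$\G$ is twist equivalent to the cone on $\Lambda$.

\eqref{a4}$\Rightarrow$\eqref{a5}. Consider the system $(L_V;(L_C)_C)$,
indexed by the maximal cliques. By Lemma \ref{lem:cliquetwist} and
\eqref{eq:tau}, its isomorphism type is unchanged by edge twists. For a cone
with apex $c$, the basis $\{v-c\}_{v\ne c}$ splits it into one-dimensional
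summands. By the Krull-Schmidt theorem, the sets $V_i$ given by Lemma
\ref{lem:KS} for the maximal cliques of $\G$ all have two elements.

Since $L_V=\bigoplus L_{V_i}$, these sets are the edges of a tree $T$ on $V$.
The equality $L_C=\bigoplus L_{C\cap V_i}$ says that $C$ induces a subtree of
$T$. As the spaces $L_C$ span $L_V$, each $V_i$ lies in some $C$. So $T$ is a
subgraph of $\G$.

\eqref{a5}$\Rightarrow$\eqref{a4}. Let $T$ be a spanning tree in which the
maximal cliques induce subtrees, and root it at a vertex $u$. If $T$ is not a
star centered at $u$, pick a child $w$ of $u$ whose set $X$ of proper
descendants is nonempty, and let $Y=V\sm(X\cup\{u,w\})$. A subtree meeting
$X$ and $Y$ contains $u$ and $w$, so $\tau=(X,Y,u,w)$ is an edge twist. By
Lemma \ref{lem:cliquetwist} and \eqref{eq:tau}, the maximal cliques of
$\G^\tau$ induce subtrees of $T^\tau$. The degree of $u$ in the tree has
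increased, so after finitely many steps we reach a cone. \qed

\begin{example}
Suppose a connected graph $\G$ has a cycle all of whose edges are
intersections of maximal cliques. An intersection of subtrees is a subtree,
so a tree witnessing dual chordality would contain this cycle. Hence $N_\G$
is not an Artin group. This applies to every flag triangulation of a compact
connected surface having a cycle of non-boundary edges. The extra-special
triangulations of \cite{PS} are of this kind.
\end{example}

\end{document}
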